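\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmp}{Main theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Additive polynomials and conic bundles]{Additive polynomials and rational points on conic bundles in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

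\thanks{\textit{Key words}: conic bundle, unirationality, weak approximation, additive polynomial}
\thanks{\textit{AMS classification}: 14M20 (14G05, 14G12, 14G17, 14F22)}

\maketitle

\small
\paragraph*{\textsc{Résumé}}
En caractéristique $2$, toute surface projective lisse fibrée en coniques sur la droite projective et possédant un point rationnel est séparablement unirationnelle. Sur un corps global, ses points rationnels sont denses dans un ouvert non vide de l'espace adélique. Le nombre de fibres singulières et leurs corps de définition sont quelconques.

\medskip

\paragraph*{\textsc{Abstract}}
Over any field of characteristic $2$, a smooth projective conic bundle over the projective line with a rational point is separably unirational. Over a global field, its rational points are dense in a non-empty open subset of the adelic space. The number of singular fibres and their fields of definition are arbitrary. Both statements hold in characteristic $p$ for families of Severi--Brauer varieties of $p$-power exponent, and the first extends to suitable families over $\PP^n$.
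\normalsize

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective geometrically integral surface over a field $k$, with a morphism $\pi:X\to\PP^1$ whose generic fibre is a smooth conic. Suppose that $X(k)\neq\emptyset$. We are interested in the following two properties.

(\textsc{Unirationality}) The variety $X$ is unirational over $k$.

(\textsc{Approximation}) The field $k$ being global, $X(k)$ is dense in a non-empty open subset of $\prod_vX(k_v)$.

Whether the first always holds is a question going back to Iskovskikh \cite{Isk}. It amounts to asking for a non-constant substitution $t=\varphi(w)$ which kills a given quaternion class in $\Br(k(t))$. The second property is predicted by the conjecture of Colliot-Thélène/Sansuc according to which $X(k)$ is dense in the Brauer--Manin set. It implies weak approximation outside a finite set of places. Each property implies, for $k$ global, that $X(k)$ is Zariski dense, and even this is open in general. Positive answers have been obtained by restricting either the field or the singular fibres.

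\noindent-- Unirationality was proved over $\mathbb{R}$ by Iskovskikh \cite{Isk} and over henselian fields by Yanchevski\u{\i} \cite{Yan}. Kollár's deformation argument \cite{Kol} applies to all large fields, a class which contains no global field.

\noindent-- Over arbitrary fields of characteristic different from $2$, Mestre \cite{Mes} treated classes with few poles, and Kollár/Mella \cite{KM} proved unirationality when there are at most seven geometric singular fibres. Over number fields, density in the Brauer--Manin set is known for Châtelet surfaces \cite{CTSSD}, for quartic del Pezzo surfaces with a rational point \cite{SS}, and for conic bundles over $\Q$ whose singular fibres all lie over rational points \cite{BMS}.

To allow arbitrary singular fibres, one has had either to assume Schinzel's hypothesis, following \cite{CTS}, or to replace rational points by zero-cycles, following Salberger \cite{Sal}. For zero-cycles over global function fields, see the recent work of Tian/Xu \cite{TX}.

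We establish both properties in characteristic $2$. This is the case $p=2$, $n=1$ of the next statement.

\begin{thmp}
Let $k$ be a field of characteristic $p>0$. Let $X$ be a smooth projective geometrically integral $k$-variety with a rational point $x$. Let $\pi:X\to\PP^n$ be a dominant morphism whose generic fibre is a Severi--Brauer variety, with class of $p$-power order in the Brauer group.

If $n\geq2$, assume moreover that $\pi$ is smooth at $x$ and that
\begin{enumerate}
\item[] (\textsc{Reduced}) the fibre over each point of codimension $1$ of $\PP^n$ contains a point at which $\pi$ is smooth.
\end{enumerate}

Then the following hold.

(1) The variety $X$ is separably unirational over $k$.

(2) If $n=1$ and $k$ is a global field, $X(k)$ is dense in a non-empty open subset of $\prod_vX(k_v)$. This subset can be chosen to contain any given rational point at which $\pi$ is smooth.
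\end{thmp}

Over a \emph{perfect} field of characteristic $2$, the substitution $t=w^2$ kills every quaternion class of $k(t)$. For conic bundles over such a field, the content of (1) is therefore the separability. Over an imperfect field, for instance a global one, this substitution does not remove the ramification at a point $t=e$ with $e$ not a square. There, to our knowledge, unirationality and Zariski density are new. The theorem makes no claim about conics in odd characteristic. Nor does it give the Hasse principle or density in the whole Brauer--Manin set, \textit{cf.} Remark \ref{limits}.

As in \cite{Isk,Yan,Mes}, we look for a polynomial $\varphi$ whose fibres over the bad points split the residues. We find it among the translates of additive polynomials. The construction rests on two classical facts: a finite permutation module over $\F_p$ embeds into the additive group, and torsors under the additive group are trivial. For approximation, we compose $\varphi$ with a global polynomial close to prescribed local ones, a step familiar from Salberger's method.

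Assertion (1) for $n=1$ is proved in \S\ref{unir} and assertion (2) in \S\ref{approx}. The base $\PP^n$ is treated in \S\ref{general}, and \S\ref{normic} contains an application to norm equations.

\section{Conventions and preliminaries}\label{prelim}

\textbf{Conventions.}
All fields have characteristic $p>0$. We write $k_s\subset\bar k$ for separable and algebraic closures of $k$, and $G=\Aut(\bar k/k)=\Gal(k_s/k)$. A variety is \emph{separably unirational} if it receives a dominant, generically smooth rational map from a projective space, defined over the ground field. If $k$ is global and $v$ is a place, $k_v$, $O_v$ and $\kappa_v$ denote the completion, its ring of integers and its residue field, and we fix an embedding $\bar k\subset\overline{k_v}$. For $\chi\in H^1(F,\Q/\Z)$ and $f\in F^*$, the cyclic class $(\chi,f)\in\Br(F)$ vanishes when $f$ is a norm from the extension cut out by $\chi$.

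\smallskip
\textbf{Brauer classes on the line.}
We use Faddeev's description of the classes split by $k_s(t)$, in a form valid over imperfect fields.

\begin{lem}\label{faddeev}
Let $\alpha\in\Br(k(t))$ have $p$-power order and be split by $k_s(t)$. Then
\begin{equation}\label{form}
\alpha=\alpha_0+\sum_i\cores_{L_i(t)/k(t)}(\chi_i,\,t^{q_i}-e_i).
\end{equation}
Here the sum is finite, $\alpha_0\in\Br(k)$, the fields $L_i=k(e_i)$ are separable over $k$, the $q_i\geq 1$ are powers of $p$, and the $\chi_i\in H^1(L_i,\Q/\Z)$ have $p$-power order. The polynomials $P_i=N_{L_i/k}(t^{q_i}-e_i)$ are irreducible and distinct.
\end{lem}

\begin{proof}
The class lies in $H^2(G,k_s(t)^*)$. The $G$-module $k_s(t)^*$ is the direct sum of $k_s^*$ and the free abelian group on the monic irreducible polynomials of $k_s[t]$. These have the form $t^q-e$ with $q$ a power of $p$. By Shapiro's lemma, the orbit of $t^q-e$ contributes the direct summand $H^2(k(e),\Z)=H^1(k(e),\Q/\Z)$, embedded by $\chi\mapsto\cores(\chi,t^q-e)$.
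\end{proof}

With this notation we put
$$\omega=\sum_iq_i\cores_{L_i/k}\chi_i\in H^1(k,\Q/\Z).$$

\begin{lem}\label{infty}
Embed $k(t)$ into $k((s))$ by sending $t$ to a series with leading term $cs^{-m}$, where $m\geq1$. If $\alpha$ vanishes over $k((s))$, then $m\omega=0$ and $\alpha_0+(\omega,c)=0$.
\end{lem}

\begin{proof}
The image of $\alpha$ in $H^2(G,(k_s\otimes_kk((s)))^*)\subset\Br(k((s)))$ is zero. Apply the two $G$-equivariant homomorphisms given by the valuation and by the leading coefficient. They send $t^{q_i}-e_i$ to $-mq_i$ and to $c^{q_i}$ respectively.
\end{proof}

\begin{lem}\label{tame}
In the main theorem with $n=1$, the class $\alpha$ of the generic fibre is split by $k_s(t)$.
\end{lem}

\begin{proof}
By Tsen's theorem the generic fibre of $X_{\bar k}$ is a projective space. So $X_{\bar k}$ is rational and $H^1(X,\mathcal O_X)=0$; the birational invariance used here is classical for surfaces and is proved in \cite{CR} in general. The Picard scheme of $X$ is therefore étale. As $X(k_s)\neq\emptyset$, we get $\Pic(X_{k_s})=\Pic(X_{\bar k})$. Extend the bundle $\mathcal O(1)$ of the generic fibre to $X_{\bar k}$ and descend it to $X_{k_s}$. The generic fibre of $X_{k_s}$ is then a Severi--Brauer variety with a line bundle of degree one, so it is split.
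\end{proof}

\textbf{Splitting polynomials.}
Let $Z\subset\A^1_k$ be a finite reduced closed subscheme, and let $Z'\to Z$ be a torsor under a finite constant $p$-group $\Gamma$. For $z\in Z(\bar k)$, let $K_z$ be the smallest Galois extension of $k(z)$ over which the fibre $Z'_z$ is trivial.

We say that a non-constant $\varphi\in k[w]$ \emph{splits} $Z'$ if $K_{\varphi(w)}\subset k(w)$ for every $w\in\bar k$ with $\varphi(w)\in Z(\bar k)$. Equivalently, the map $\varphi:\varphi^{-1}(Z)(\bar k)\to Z(\bar k)$ lifts $G$-equivariantly to $Z'(\bar k)$. If $\psi$ is non-constant and $\varphi_1$ splits the pull-back of $Z'$ to $\psi^{-1}(Z)_{\rm red}$, then $\psi\circ\varphi_1$ splits $Z'$.

To a class \eqref{form} we attach such a torsor. Let $Z$ be the zero scheme of $\prod_iP_i$, and choose $N\geq1$ with $p^N\chi_i=0$ for all $i$. The residue field of the closed point $P_i$ contains $L_i$, through $e_i=t^{q_i}$. The characters $\chi_i$ thus define a $\Z/p^N$-torsor $Z'\to Z$, which we call the \emph{residue torsor} of $\alpha$.

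\begin{lem}\label{pullback}
If $\varphi$ has leading coefficient $b$ and splits the residue torsor of $\alpha$, then $\varphi^*\alpha=\alpha_0+(\omega,b)$ in $\Br(k(w))$.
\end{lem}

\begin{proof}
Let $K_i/L_i$ be the cyclic extension cut out by $\chi_i$. The polynomial $\varphi^{q_i}-e_i$ is $b^{q_i}$ times a product of monic irreducible polynomials $f\in L_i[w]$. By hypothesis each field $L_i[w]/(f)$ contains $K_i$. Hence $f$ is the norm of the minimal polynomial over $K_i$ of one of its roots. It follows that $(\chi_i,\varphi^{q_i}-e_i)=(\chi_i,b^{q_i})$, and the projection formula concludes the proof.
\end{proof}

\section{The case $n=1$: unirationality}\label{unir}

The whole article depends on the next proposition. We first deduce assertion (1) of the main theorem for $n=1$ from its part (a), and prove the proposition afterwards. Part (b) will be used in \S\ref{approx}.

\begin{prop}\label{key}
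Let $k$ be infinite. Let $Z\subset\A^1_k$ be finite and reduced, and let $Z'\to Z$ be a torsor under a finite $p$-group $\Gamma$.

(a) There is a polynomial $\varphi\in k[w]$ which splits $Z'$ and whose derivative is a non-zero constant.

(b) Suppose that $k$ is global. Let $S$ be a finite set of places such that $Z'$ becomes trivial over $Z\times_kk_v$ for all $v\in S$, and let $t_v\in k_v$ be given for $v\in S$. Then in (a) we may also require $t_v\in\varphi(k_v)$ for all $v\in S$.
\end{prop}

\begin{cor}\label{kill}
Let $k$ be infinite, and let $\alpha\in\Br(k(t))$ have $p$-power order and be split by $k_s(t)$. Suppose that $\alpha$ vanishes under a $k$-embedding $k(t)\subset k((s))$ for which $t$ has a pole. Then $\varphi^*\alpha=0$ for some $\varphi\in k[w]$ with non-zero constant derivative.
\end{cor}

\begin{proof}
By Lemma \ref{infty} there is $c\in k^*$ with $\alpha_0+(\omega,c)=0$. Put $\psi(u)=cu^{p^N}+u$. Proposition \ref{key}(a) gives a polynomial $\varphi_1$, with leading coefficient $b$ say, which splits the pull-back of the residue torsor by $\psi$. Then $\varphi=\psi\circ\varphi_1$ splits the residue torsor, has non-zero constant derivative, and has leading coefficient $cb^{p^N}$. Since $p^N\omega=0$, Lemma \ref{pullback} gives $\varphi^*\alpha=\alpha_0+(\omega,c)=0$.
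\end{proof}

\begin{proof}[Proof of assertion (1) of the main theorem for $n=1$]
Assume first that $k$ is infinite. Choose the coordinate $t$ so that $\pi(x)=\infty$. The completed local ring of $X$ at $x$ is a power series ring over $k$, and $1/t$ is a non-zero element of its maximal ideal. Restrict it to a $k$-line on which its leading form does not vanish. We obtain an embedding $k(t)\subset k((s))$ for which $t$ has a pole, together with a $k((s))$-point of the generic fibre. So $\alpha$ vanishes over $k((s))$.

By Lemma \ref{tame} and Corollary \ref{kill}, the generic fibre becomes a projective space over the separable extension $k(w)$ of $k(t)$ given by $t=\varphi(w)$. Hence $k(X)$ has a finite separable extension which is purely transcendental over $k$.

If $k$ is finite, apply this over $k(y)$. We find that $X\times\A^1$ is separably unirational over $k$, and so is $X$.
\end{proof}

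The following lemma collects the classical facts that we need; on additive polynomials see \cite[Chapter 1]{Goss}.

\begin{lem}\label{embed}
Let $k$ be infinite, let $E$ be a finite continuous $G$-set, and let $M$ be the $G$-module of maps $E\to\F_p$.

(i) There are an injective $G$-homomorphism $\iota:M\to k_s$ and an additive polynomial $A\in k[w]$, with non-zero constant derivative, whose set of roots is $\iota(M)$.

(ii) For any such $\iota$ and any $M$-torsor $T$ in finite continuous $G$-sets, there is a $G$-equivariant map $j:T\to k_s$ such that $j(\tau+m)=j(\tau)+\iota(m)$.
\end{lem}

\begin{proof}
(i) The equivariant maps $c:E\to k_s$ form a $k$-vector space, which spans $k_s^E$ over $k_s$ by Galois descent. For each non-zero $m\in M$, the equation $\sum_zm(z)c(z)=0$ therefore defines a proper subspace. As $k$ is infinite, some $c$ lies in none of these subspaces. Put $\iota(m)=\sum_zm(z)c(z)$ and $A(w)=\prod_{m\in M}(w-\iota(m))$. The roots of $A$ are simple and form a $G$-stable subgroup of $k_s$. So $A$ is additive, has coefficients in $k$, and has non-zero constant derivative.

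(ii) Choose $\tau_0\in T$. Since $H^1(G,k_s)=0$, there is $b\in k_s$ with $\iota(\sigma\tau_0-\tau_0)=\sigma b-b$ for all $\sigma\in G$. Put $j(\tau_0+m)=b+\iota(m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We begin with the case $\Gamma=\Z/p$. Put $E=Z(\bar k)\subset\bar k$, and take $M$, $\iota$, $A$ as in Lemma \ref{embed}.

For $z\in E$, the set $A^{-1}(z)\subset\bar k$ is a torsor under $M$, acting through $\iota$. Let $Y_z$ be its quotient by the subgroup $\{m\in M:m(z)=0\}$. This is a $\Z/p$-torsor. Writing $[y]\in Y_z$ for the class of $y\in A^{-1}(z)$, we have
$$[y+\iota(m)]=[y]+m(z).$$
An element $\sigma\in G$ induces isomorphisms of $\Z/p$-torsors $Y_z\to Y_{\sigma z}$ and $Z'_z(\bar k)\to Z'_{\sigma z}(\bar k)$.

Let $T$ be the set of families $\tau=(\tau_z)_{z\in E}$ of isomorphisms of $\Z/p$-torsors $\tau_z:Y_z\to Z'_z(\bar k)$. The rules
$$(\tau+m)_z=\tau_z+m(z),\qquad(\sigma\tau)_{\sigma z}=\sigma\circ\tau_z\circ\sigma^{-1}$$
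make $T$ an $M$-torsor in $G$-sets. Choose $j:T\to k_s$ as in Lemma \ref{embed}(ii). The element $a=A(j(\tau))\in k_s$ does not depend on $\tau$. It is therefore fixed by $G$ and lies in $k$. We put
$$\varphi(w)=A(w)-a.$$

Let $w\in\bar k$ satisfy $\varphi(w)=z\in E$. For any $\tau\in T$ we have $A(w-j(\tau))=z$, so we may define
$$\ell(w)=\tau_z\big([w-j(\tau)]\big)\in Z'_z(\bar k).$$
Replacing $\tau$ by $\tau+m$ subtracts $m(z)$ from the argument and adds $m(z)$ to the map $\tau_z$. Thus $\ell(w)$ does not depend on $\tau$. Computing $\ell(\sigma w)$ by means of $\sigma\tau$, we find $\ell(\sigma w)=\sigma\ell(w)$. Hence $\varphi$ splits $Z'$, which proves (a).

For (b) we choose $\iota$ and $A$ with more care. For $\lambda\in k^*$, the pair formed by $\lambda\iota$ and $\lambda A(w/\lambda)$ again satisfies Lemma \ref{embed}(i). Since $A'(0)\neq0$, the set $A(F)$ contains a neighbourhood of $0$ in $F$ for every finite extension $F$ of $k_v$. Taking $\lambda$ large at all places of $S$, we may thus assume that
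$$t_v\in A(k_v)\quad\text{and}\quad z\in A(k_v(z))\qquad(v\in S,\ z\in E).$$
Construct $\varphi$ from this pair as above.

Fix $v\in S$, and let $G_v\subset G$ be the decomposition group. The stabiliser of $z$ in $G_v$ fixes a point of $A^{-1}(z)$, so it acts trivially on $Y_z$. By hypothesis it also acts trivially on $Z'_z(\bar k)$. Choose $\tau_z$ arbitrarily for one $z$ in each $G_v$-orbit of $E$, and transport it by $G_v$. This defines an element $\tau\in T$ fixed by $G_v$, so that $j(\tau)\in k_v$. The identity $\varphi(w+j(\tau))=A(w)$ gives $\varphi(k_v)=A(k_v)$, and this set contains $t_v$.

For general $\Gamma$ we argue by induction on its order, taking $\varphi=w$ when $\Gamma$ is trivial. Let $\Gamma_1$ be a normal subgroup of index $p$. The case just treated gives a polynomial $\varphi_1$ and a $Z$-morphism $Z_1=\varphi_1^{-1}(Z)\to Z'/\Gamma_1$. Let $Z_1'\to Z_1$ be the pull-back of the $\Gamma_1$-torsor $Z'\to Z'/\Gamma_1$. By induction it is split by some $\varphi_2$, and then $\varphi_1\circ\varphi_2$ splits $Z'$.

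In the situation of (b), we can write $t_v=\varphi_1(u_v)$ with $u_v\in k_v$. Over $k_v$ we have $Z'\simeq Z\times\Gamma$. So the torsor $Z'\to Z'/\Gamma_1$ is trivial over $k_v$, and the same holds for $Z_1'\to Z_1$. By induction we can therefore arrange that $u_v\in\varphi_2(k_v)$ for all $v\in S$.
\end{proof}

\begin{rem}
For $\Gamma=\Z/p$ the polynomial $\varphi$ has degree $p^r$, where $r$ is the number of geometric points of $Z$. It is geometrically a Galois cover with group $(\Z/p)^r$. In characteristic $\neq p$ such a group cannot act faithfully on a curve of genus zero once $r\geq3$. This is why the method reaches only the $p$-primary part of the Brauer group.
\end{rem}

\section{The case $n=1$ over a global field: approximation}\label{approx}

In this section $k$ is a global field. We keep the notation of \S\ref{prelim} for a class $\alpha$ of the form \eqref{form} and for its residue torsor $Z'\to Z$. Assertion (2) of the main theorem will follow from the next proposition, whose proof takes up the rest of the section.

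\begin{prop}\label{keyapprox}
Suppose that $\alpha_0=0$ and $\omega=0$. There are a finite set of places $S_0$ and real numbers $R_v$ for $v\in S_0$ with the following property. Let $S\supset S_0$ be finite, and let $t_v\in k_v\setminus Z(k_v)$ for $v\in S$ satisfy
$$|t_v|_v>R_v\quad(v\in S_0),\qquad\alpha(t_v)=0\quad(v\in S\setminus S_0).$$
Then there is $t_0\in k$, arbitrarily close to $t_v$ for all $v\in S$, with $\alpha(t_0)=0$.
\end{prop}

\begin{proof}[Proof of assertion (2) of the main theorem]
By assertion (1), $X(k)$ is Zariski dense. So we may suppose that $\pi$ is smooth at $x$, and we choose $t$ with $\pi(x)=\infty$. There is a section of $\pi$ over $k[[1/t]]$. Lemmas \ref{tame} and \ref{infty}, the latter with $m=1$, give $\omega=0$ and $\alpha_0=0$. Take $S_0$ and $R_v$ from the proposition.

Let $\Omega$ be the set of $(x_v)\in\prod_vX(k_v)$ such that $|\pi(x_v)|_v>R_v$ for $v\in S_0$, the value $\pi(x_v)=\infty$ being allowed. It is open and contains $x$. Let us approximate $(x_v)\in\Omega$ at a finite set of places $S\supset S_0$.

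Choose a dense open $U\subset\A^1\setminus Z$ over which $X$ is a Severi--Brauer scheme with class $\alpha$. As $X$ is smooth, we may move the $x_v$ slightly and assume that $t_v=\pi(x_v)\in U(k_v)$. Then $\alpha(t_v)=0$. The proposition gives $t_0\in U(k)$ close to the $t_v$ such that $X_{t_0}$ is a projective space over $k$. By the implicit function theorem, $X_{t_0}$ has $k_v$-points close to $x_v$ for $v\in S$. We conclude by weak approximation on $X_{t_0}$.
\end{proof}

We may assume that $Z\neq\emptyset$, since otherwise $\alpha=0$. Choose $S_0$ so that for every $v\notin S_0$:

(A) the minimal polynomial of each $e_i$ is integral at $v$ and separable modulo $v$, and $\chi_i$ is unramified above $v$;

(B) the $P_i$ are pairwise coprime modulo $v$;

(C) if $q_i>1$, then $v(P_i(y))\leq1$ for all $y\in O_v$.

\noindent Only (C) needs a justification. Let $\partial$ be a non-zero derivation of $k$. Its kernel is $k^p$, and its continuous extension to $k_v$ preserves $O_v$ for all but finitely many $v$. If $q_i>1$, the irreducible polynomial $P_i$ lies in $k[t^p]$, so its coefficients do not all lie in $k^p$. Applying $\partial$ to these coefficients gives a non-zero polynomial $P_i^\partial$ of smaller degree. It is prime to $P_i$, and remains so modulo all but finitely many $v$. Now $\partial(P_i(y))=P_i^\partial(y)$. So $v(P_i(y))\geq2$ would make $y$ a common root of $P_i$ and $P_i^\partial$ modulo $v$.

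Fix a place $v$. For $z\in Z(\bar k)$ put $K_{z,v}=K_zk_v$, and let $\kappa(z)$ be the residue field of $k_v(z)$. We call a polynomial $\psi\in k_v[u]$ \emph{admissible} if its degree is a power of $p$ and if, for each $z\in Z(\bar k)$, at least one of the following conditions holds.

(i) The polynomial $\psi-z$ is separable, and $K_{z,v}\subset k_v(u)$ for each of its roots $u$.

(ii) The extension $K_{z,v}/k_v(z)$ is unramified. The monic polynomial proportional to $\psi-z$ has integral coefficients, and for each root $\bar u$ of its reduction, $\kappa(z)(\bar u)$ contains the residue field of $K_{z,v}$.

In case (ii), Hensel's lemma again gives $K_{z,v}\subset k_v(u)$ for every root $u$ of $\psi-z$. So an admissible polynomial splits $Z'$ over $k_v$. Admissibility is an open condition on polynomials of a given degree: for (i) this is Krasner's lemma, and for (ii) the reduction is locally constant. Finally, if $\psi(u)$ is admissible, so is $\psi(u^p-u)$, because $u^p-u$ is monic, integral and has derivative $-1$.

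\begin{lem}\label{local}
For a suitable choice of the $R_v$, every $t_v$ as in Proposition \ref{keyapprox} is the value at $0$ of an admissible polynomial $\psi_v\in k_v[u]$.
\end{lem}

\begin{proof}
Suppose first that $v\in S_0$. Let $\Sigma$ be the $G$-set of all sections of the map $Z'(\bar k)\to Z(\bar k)$. Its cardinality is a power of $p$. As $k$ is infinite, there is a separable polynomial $g\in k[u]$ with $g(0)=1$ whose set of roots is isomorphic to $\Sigma$ as a $G$-set. An element of $G$ which fixes a section and a point $z$ fixes a point of $Z'_z$. Hence $K_z\subset k(z,u_0)$ for every root $u_0$ of $g$ and every $z$.

Put $\psi_v=t_vg$, so that $\psi_v-z=t_v(g-z/t_v)$. If $|t_v|_v$ is large enough, this polynomial is separable for every $z$. By Krasner's lemma, each of its roots then generates over $k_v(z)$ a field containing a root of $g$. Thus (i) holds, and this defines $R_v$.

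Suppose now that $v\notin S_0$. All $z\in Z(\bar k)$ are integral at $v$, and by (A) and (B) their reductions are distinct. Each $K_{z,v}/k_v(z)$ is unramified, of degree dividing $p^N$. Let $q=\#\kappa_v$, let $m$ be a common multiple of the integers $p^N[\kappa(z):\kappa_v]$, and put
$$\rho(u)=u^{q^m}-u.$$
We shall use the following fact.

\smallskip
$(\star)$ \emph{If $\rho(\bar u)\in\F_{q^m}^*$, then $\kappa(z)(\bar u)$ contains the residue field of $K_{z,v}$ for all $z$.}
\smallskip

\noindent Indeed, $\bar u$ lies in $\F_{q^{mp}}$ but not in $\F_{q^m}$. Its degree over $\kappa_v$ is therefore divisible by the $p$-part of $m$. It follows that $[\kappa(z)(\bar u):\kappa_v]$ is divisible by $p^N[\kappa(z):\kappa_v]$.

There are three cases.

\noindent-- Suppose that $t_v\notin O_v$. Take $\psi_v=t_v(1+\rho)$. The monic polynomial proportional to $\psi_v-z$ reduces to $\rho+1$, so (ii) holds by $(\star)$.

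\noindent-- Suppose that $t_v\in O_v$, and that $K_{z,v}=k_v(z)$ whenever $z$ and $t_v$ have the same reduction. Take $\psi_v=t_v+\rho$. If $\bar z\neq\bar t_v$, then (ii) holds by $(\star)$. If $\bar z=\bar t_v$, it holds trivially.

\noindent-- In the remaining case $t_v\in O_v$ has the same reduction as a root $z_0$ of some $P_i$, and $d=[K_{z_0,v}:k_v(z_0)]>1$. By Hensel's lemma, $e=z_0^{q_i}$ lies in $O_v$. Let $\chi$ be the component of $\chi_i$ at the place of $L_i$ given by $e_i\mapsto e$. It is unramified of order $d$. Expand \eqref{form} at $t_v$ over the places of the $L_j$ above $v$. Every other term pairs an unramified character with a unit, so
$$0=\alpha(t_v)=(\chi,\,t_v^{q_i}-e).$$
Hence $d$ divides $v(t_v^{q_i}-e)=v(P_i(t_v))>0$. By (C) we must have $q_i=1$ and $z_0=e$.

Put $K=K_{z_0,v}$. We can write $t_v-e=N_{K/k_v}(-\xi)$ with $\xi\in K$ of positive valuation. Let $\sigma$ generate $\Gal(K/k_v)$. After multiplying $\xi$ by $\sigma(y)/y$ for a general $y\in K^*$, we may assume that its conjugates $\xi_1,\dots,\xi_d$ are distinct. Take
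$$\psi_v=e+\prod_{j=1}^d(\rho-\xi_j).$$
Then $\psi_v(0)=t_v$, and (i) holds for $z=z_0$. For $z\neq z_0$, a root $\bar u$ of the reduction of $\psi_v-z$ satisfies $\rho(\bar u)^d=\bar z-\bar e\in\F_{q^m}^*$. As $d$ is a power of $p$, we get $\rho(\bar u)\in\F_{q^m}^*$. So (ii) holds by $(\star)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyapprox}]
Take the polynomials $\psi_v$, $v\in S$, of Lemma \ref{local}. Their degrees are powers of $p$. By substituting $u^p-u$ for $u$ repeatedly, we may assume that they all have the same degree. By weak approximation, choose $\psi\in k[u]$ of that degree and close to every $\psi_v$. Then $\psi$ is admissible at each $v\in S$, and $\psi(0)$ is as close as we wish to $t_v$.

The pull-back of $Z'$ to $\psi^{-1}(Z)_{\rm red}$ is thus trivial over $k_v$ for all $v\in S$. By Proposition \ref{key}(b), it is split by a polynomial $\varphi_1\in k[w]$ which has a root $w_v\in k_v$ for each $v\in S$. The polynomial $\varphi=\psi\circ\varphi_1$ splits $Z'$. Since $\alpha_0=0$ and $\omega=0$, Lemma \ref{pullback} gives $\varphi^*\alpha=0$.

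Choose $w_0\in k$ close to all the $w_v$, and put $t_0=\varphi(w_0)$. Then $t_0$ is close to $\varphi(w_v)=\psi(0)$, hence to $t_v$, for every $v\in S$. In particular $t_0\notin Z$, and $\alpha(t_0)=(\varphi^*\alpha)(w_0)=0$.
\end{proof}

\begin{rem}\label{limits}
All the substitutions used here are polynomial, so they pass through the point $t=\infty$, where a soluble fibre is given in advance. The argument spreads out an existing rational point and does not produce a first one. Moreover, Lemma \ref{pullback} applies to every class \eqref{form} with $\omega=0$ whose residue torsor is split by $\varphi$. Such a class takes the same value at $t_0$ as at $\infty$. Reaching the whole Brauer--Manin set would therefore require a further idea.
\end{rem}

\section{The general case}\label{general}

We now prove assertion (1) for $n\geq2$, by applying Corollary \ref{kill} to the generic line through $\pi(x)$. The projectivity of $X$ plays no role in this section.

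\begin{proof}[Proof of assertion (1) of the main theorem for $n\geq2$]
Let $\alpha$ be the class of the generic fibre. Choose affine coordinates $t_1,\dots,t_n$ centred at $\pi(x)$, and put
$$t=1/t_1,\qquad y_j=t_j/t_1\quad(j\geq2),\qquad F=k(y_2,\dots,y_n).$$
Then $k(\PP^n)=F(t)$, and $F$ is infinite. The line $\PP^1_F$ is the generic fibre of the projection to $\PP^{n-1}$ of the blow-up of $\PP^n$ at $\pi(x)$. Its point $t=\infty$ is the exceptional divisor. Its other closed points are points of codimension $1$ of $\PP^n$.

Since $\pi$ is smooth at $x$, it has a section over $k[[t_1,\dots,t_n]]\subset F[[1/t]]$. So $\alpha$ vanishes over $F((1/t))$. At every other closed point of $\PP^1_F$, hypothesis (\textsc{Reduced}) gives a section of $\pi$ over the strict henselisation of the local ring. Consequently the image of $\alpha$ in $\Br(F_s(t))$ vanishes in the completion at every closed point of $\PP^1_{F_s}$. A maximal order in a representing algebra is then Azumaya, so this image belongs to $\Br(\PP^1_{F_s})$. This group is zero, because $\Br(\PP^1_K)=\Br(K)$ for every field $K$ \cite[Theorem 5.6.1]{CTSk}.

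Corollary \ref{kill} thus applies over $F$. It gives a finite separable extension $F(w)$ of $F(t)$ over which the generic fibre of $\pi$ is a projective space. As $F(w)$ is purely transcendental over $k$, the variety $X$ is separably unirational.
\end{proof}

In particular, let $k$ be separably closed of characteristic $2$. A flat conic bundle over $\PP^n_k$, with smooth total space and smooth generic fibre, is separably unirational as soon as its fibres in codimension $1$ are geometrically reduced. The degree of the discriminant is arbitrary.

\section{Norm equations}\label{normic}

Proposition \ref{key} allows non-abelian groups $\Gamma$. It therefore also applies to fibrations which are not governed by a Brauer class.

\begin{prop}
Let $k$ be a field of characteristic $p$, and let $K/k$ be a finite separable extension whose Galois closure has $p$-power degree. Let $P\in k[t]$, and let $V$ be the $k$-variety
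$$N_{K/k}(\xi)=P(t)\neq0.$$
If $V(k)\neq\emptyset$, then $V$ is separably unirational over $k$.
\end{prop}

\begin{proof}
As in \S\ref{unir}, we may assume that $k$ is infinite. Let $(\xi_0,t_0)\in V(k)$, and put $f(u)=P(t_0+1/u)$. Then $f(\infty)=N_{K/k}(\xi_0)\neq0$. Let $Z\subset\A^1$ be the set of zeros and poles of $f$, and let $\widetilde K$ be the Galois closure of $K/k$. By Proposition \ref{key}(a), the torsor $Z\times_k\Spec\widetilde K\to Z$ is split by a polynomial $\varphi$ with non-zero constant derivative.

The function $f(\varphi(w))$ is $f(\infty)$ times a product of integral powers of monic irreducible polynomials whose residue fields contain $K$. Each of these polynomials is a norm from $K[w]$. So $f(\varphi(w))$ is a norm from $K(w)$.

After the separable base change $t=t_0+1/\varphi(w)$, the variety $V$ thus becomes birational to $\A^1\times R^1_{K/k}\mathbb G_m$. Every torus is the quotient of a quasi-trivial torus by a subtorus, and hence is separably unirational.
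\end{proof}

For example, let $p=2$ and let $a\in k$ not be of the form $b^2+b$. Then the surface
$$x^2+xy+ay^2=P(t)$$
is separably unirational whenever it has a rational point with $P(t)\neq0$, whatever the degree and the factorisation of $P$.

\begin{thebibliography}{99}

\bibitem{BMS} T.~D. Browning, L. Matthiesen, A.~N. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. \textbf{180} (2014), 381--402.

\bibitem{CR} A. Chatzistamatiou, K. Rülling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem{CTS} J.-L. Colliot-Thélène, J.-J. Sansuc, \emph{Sur le principe de Hasse et l'approximation faible, et sur une hypothèse de Schinzel}, Acta Arith. \textbf{41} (1982), 33--53.

\bibitem{CTSSD} J.-L. Colliot-Thélène, J.-J. Sansuc, P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Châtelet surfaces I, II}, J. reine angew. Math. \textbf{373} (1987), 37--107; \textbf{374} (1987), 72--168.

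\bibitem{CTSk} J.-L. Colliot-Thélène, A.~N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{Goss} D. Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.

\bibitem{Isk} V.~A. Iskovskikh, \emph{Rational surfaces with a pencil of rational curves}, Mat. Sb. \textbf{74} (1967), 608--638.

\bibitem{Kol} J. Kollár, \emph{Rationally connected varieties over local fields}, Ann. of Math. \textbf{150} (1999), 357--367.

\bibitem{KM} J. Kollár, M. Mella, \emph{Quadratic families of elliptic curves and unirationality of degree $1$ conic bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

\bibitem{Mes} J.-F. Mestre, \emph{Annulation, par changement de variable, d'éléments de $\Br_2(k(x))$ ayant quatre pôles}, C. R. Acad. Sci. Paris Sér. I \textbf{319} (1994), 529--532.

\bibitem{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988), 505--524.

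\bibitem{SS} P. Salberger, A.~N. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. \textbf{63} (1991), 517--536.

\bibitem{TX} Z. Tian, Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem{Yan} V.~I. Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles and splitting fields of simple central algebras}, Dokl. Akad. Nauk BSSR \textbf{29} (1985), 1061--1064.

\end{thebibliography}

\end{document}
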